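\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[theo]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bt}{\boxtimes}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\qdim}{qdim}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Res}{Res}

\title{\bf Contragredients of $C_1$-cofinite modules, the operator product
expansion and the tensor product theory}
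\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a strongly finitely generated, self-contragredient vertex operator
algebra of CFT type. We prove that the contragredient of a $C_1$-cofinite
$V$-module is $C_1$-cofinite. It follows that the $C_1$-cofinite modules form
a rigid abelian braided tensor category whose objects have finite length.
Neither rationality, nor $C_2$-cofiniteness, nor any knowledge of the modules
is assumed. The quasi-lisse case was conjectured by Creutzig, McRae and Yang.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

A tensor category of modules for a vertex operator algebra rests on the
associativity of intertwining operators, that is, on the operator product
expansion. In \cite{H1}, Huang proved this associativity, and obtained a
braided tensor category of modules, for every vertex operator algebra with a
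conformal subalgebra that is a tensor product of minimal Virasoro vertex
operator algebras. He later replaced the Virasoro null vectors by
$C_1$-cofiniteness \cite{H2}. With the logarithmic theory of Huang, Lepowsky
and Zhang \cite{HLZ}, this covers $C_2$-cofinite algebras \cite{H3}.

Beyond that case one works with the category $\cC$ of $C_1$-cofinite modules.
It is closed under tensor products by Nahm \cite{N} and Miyamoto \cite{Mi},
and Huang has shown that it is always a braided monoidal category \cite{H4}.
It has not been known, however, to be abelian (see \cite{MN}), or to have
objects of finite length, or to have duals. McRae \cite{M2} recently proved
all three properties for a simple self-contragredient algebra, \emph{under the
hypothesis that $\cC$ is closed under contragredients}. Outside the
$C_2$-cofinite case this hypothesis has been checked family by family, for
instance for Virasoro algebras \cite{CJORY} and for many affine algebras
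\cite{CY}. Creutzig, McRae and Yang conjectured that it holds for simple
self-contragredient quasi-lisse algebras of CFT type
\cite[Conjecture 1.1]{CMY}.

In this paper we prove the hypothesis for every strongly finitely generated
self-contragredient vertex operator algebra of CFT type. This settles the
conjecture, with no condition on the associated variety. An example shows that
self-contragredience cannot be omitted. We do not know whether finite strong
generation can be omitted.

The proof has three parts. First we establish associativity when one of the
input modules is only finitely generated. The method is that of \cite{H2}, in
a formulation close to Moriwaki's \cite{Mo}. Next we find a linear relation
among the braids acting on a tensor power of a module $W\in\cC$. The counting
of braids is due to Etingof and Penneys \cite{EP}, and its use to produce a
coevaluation is taken from \cite{M1,M2}. The growth estimate in \cite{M2}
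assumes $W'\in\cC$, and we replace it by an estimate of quantum dimensions in
the sense of \cite{DJX}. Finally, if $W'\notin\cC$, then $W'$ carries a
Whittaker functional, analogous to the irregular vectors of \cite{G}. We rule
this out by means of a Wronskian of correlation functions.

Section 1 recalls the tensor product theory, and Section 2 collects facts on
finitely generated modules. The results are stated in Section 3. Theorem
\ref{assoc}, Proposition \ref{sym}, Theorem \ref{dual} and Theorem \ref{main}
are proved in Sections 4, 5, 6 and 7, respectively.

\section{Tensor products and correlation functions}

Throughout, $V$ is a vertex operator algebra of CFT type, so that
$V=\C\mathbf{1}\oplus V_+$ with $V_+=\bigoplus_{n>0}V_{(n)}$. We assume that
$V$ is strongly generated by finitely many homogeneous elements of $V_+$,
called the \emph{generators}. We write $Y(u,x)=\sum u_kx^{-k-1}$. The letter
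$u$ denotes a homogeneous element of $V$, and $\Delta$ denotes its weight.

A \emph{module} is a generalized module $M=\bigoplus M_{[n]}$ such that
$M_{\le m}=\bigoplus_{\re n\le m}M_{[n]}$ is finite-dimensional for all real
$m$. Finitely generated grading-restricted generalized modules are modules in
this sense. We write $M'$ for the contragredient, $\overline M$ for the
algebraic completion, and $\theta=e^{2\pi iL(0)}$ for the twist. Put
\[
C_1(M)=\operatorname{span}\{u_{-1}w\mid u\in V_+,\ w\in M\},\qquad
d(M)=\dim M/C_1(M).
\]
Let $\cC$ be the category of modules with $d(M)<\infty$. Its objects are
finitely generated, and it is closed under quotients and finite direct sums.
Intertwining operators may be logarithmic. The constant $C$ may change from
line to line.

Place modules $M_1,\dots,M_n$ at distinct points $z_1,\dots,z_n\in\C$. For a
rational function $f(\zeta)$ with no other finite poles, let $u(f)$ be the
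operator on $M_1\otimes\cdots\otimes M_n$ that is the sum over $i$ of
$\Res_xf(z_i+x)Y(u,x)$ acting on $M_i$. Then
\begin{equation}\label{comm}
[u(f),v(g)]=\sum_{j\ge0}(u_jv)\bigl(f^{(j)}g/j!\bigr),\qquad
(L(-1)u)(f)=-u(f').
\end{equation}
Let $\sum_{k\le\deg f}f_k\zeta^k$ be the expansion of $f$ at infinity. Each
mode in $\sum f_ku_k$ raises weights by at least $\Delta-1-\deg f$. We call
this number the \emph{height} of $u(f)$.

A \emph{correlation function of type} $(N;M_1,\dots,M_n)$ is a family of
linear forms $I$ on $N'\otimes M_1\otimes\cdots\otimes M_n$, holomorphic on the
universal cover of the space of distinct $z_1,\dots,z_n$, such that
\[
I(\nu\otimes u(f)t)=\sum_kf_k\,I((\nu\circ u_k)\otimes t),\qquad
\partial_{z_i}I=I\circ L(-1)^{(i)}.
\]
The first relations are the \emph{Ward identities}. For $n=2$ the correlation
functions are the functions
$\langle\nu,e^{z_2L(-1)}\cY_1(w_1,z_1-z_2)w_2\rangle$, with $\cY_1$ an
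intertwining operator.

A tensor product $M_1\bt M_2$ is a module with a universal intertwining
operator, which we always denote by $\cY$. The coefficients of $\cY$ span
$M_1\bt M_2$, and $\bt$ is right exact. Place $M_1$ at $1$ and $M_2$ at $0$.
Call $\xi\in(M_1\otimes M_2)^*$ \emph{continuous} if, for each $u$, we have
$\xi\circ u(f)=0$ when $\deg f$ is sufficiently negative. This is the
$P(1)$-compatibility condition.

\begin{theo}[{\cite[Parts III and IV]{HLZ}}]\label{hlz}
The continuous functionals form a weak $V$-module, the action being
contragredient to that of the operators $u(\zeta^k)$. Intertwining operators
$\cY_1$ of type $\binom{N}{M_1\,M_2}$ correspond bijectively to homomorphisms
from $N'$ to this weak module, by
$\nu\mapsto\langle\nu,\cY_1(\cdot,1)\cdot\rangle$.
\end{theo}

We shall also use adjoints \cite{FHL}, \cite[Part II]{HLZ}. Put
$\iota_x=e^{xL(1)}e^{\pi iL(0)}x^{-2L(0)}$. The formula
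\[
\langle\cY_1^\dagger(w_1,x)\nu,w_2\rangle
=\langle\nu,\cY_1(\iota_xw_1,x^{-1})w_2\rangle
\]
defines a bijection from type $\binom{N}{M_1\,M_2}$ to type
$\binom{M_2'}{M_1\,N'}$. The operator $\cY_1^{\dagger\dagger}$ differs from
$\cY_1$ by a twist on $M_1$. For a function
$I(\nu,w_1,w_2,w_3;z_1,z_2)$, with $w_3$ placed at $0$, define its
\emph{inversion} to be
$I(\nu,\iota_{z_1}w_1,\iota_{z_2}w_2,w_3;z_1^{-1},z_2^{-1})$. Inversion
commutes with analytic continuation and acts on products and iterates by
\begin{equation}\label{inv}
\begin{aligned}
\cY_1(w_1,z_1)\cY_2(w_2,z_2)&\longmapsto
\cY_2^\dagger(w_2,z_2)\cY_1^\dagger(w_1,z_1),\\
\cY_1(\cY_2(w_1,z_1-z_2)w_2,z_2)&\longmapsto
\cY_1^\dagger(\cY_2(w_1,z_1-z_2)w_2,z_2),
\end{aligned}
\end{equation}
up to twists that depend on the branches. The first line is immediate. The
second follows from the $L(0)$- and $L(1)$-conjugation formulas, which give
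\[
\iota_{z_2}\cY_2(w_1,z_1-z_2)
=\cY_2(\iota_{z_1}w_1,z_1^{-1}-z_2^{-1})\iota_{z_2}.
\]

\section{Finitely generated modules and their slopes}

Let $M$ be finitely generated, and choose $M_0=M_{\le m_0}$ generating $M$.
Let $G_pM$ be the span of the monomials $u^1_{k_1}\cdots u^a_{k_a}w$ with
$w\in M_0$, $u^i\in V_+$ and $\sum(\wt u^i-1)\le p$. By the commutator
formula, $G_pM$ is spanned by those monomials in which every mode raises
weights.

For $0\le s<1$, let $M^s$ be the span of the $u_kw$ with $u\in V_+$, $w\in M$
and $k+1\le s\Delta$. Define $M^{s-}$ in the same way with $k+1<s\Delta$. Thus
$M^0=C_1(M)$.

\begin{lemma}\label{slope}
In the definitions of $M^s$ and $M^{s-}$ one may take $u$ to be a generator.
If $M$ is finitely generated, there is a least $s$ for which $M^s$ has finite
codimension. This number, the \emph{slope} of $M$, lies in a finite set
depending only on $V$. If it is positive, then $M^{s-}$ has infinite
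codimension.
\end{lemma}

\begin{proof}
Since $s<1$, the commutator formula has the following consequence.
\begin{quote}
$(*)$ If $k+l+2\le s(\wt v+\wt v')$, then $[v_k,v'_l]$ is a combination of
modes $u_m$ with $u\in V_+$, $\Delta<\wt v+\wt v'$ and $m+1<s\Delta$.
\end{quote}
The space $V_+$ is spanned by the generators and the elements $L(-1)v$ and
$v_{-1}v'$ with $v,v'\in V_+$. We use induction on weight. For $L(-1)v$, use
$(L(-1)v)_k=-kv_{k-1}$. The mode $(v_{-1}v')_k$ is a sum of products of $v_a$
and $v'_b$ with $(a+1)+(b+1)=k+1$. In each product one factor satisfies the
required inequality, and $(*)$ allows us to move it to the left. This proves
the first assertion.

Hence $M^s$ can change only at the numbers $k/\Delta$, with $\Delta$ the weight
of a generator. For $s$ close to $1$, it contains the images of all modes that
raise weights, so $M=M_0+M^s$. The other assertions follow.
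\end{proof}

A finitely generated module thus lies in $\cC$ if and only if it has slope $0$.

Fix $0\le r<1$, a module $A\in\cC$ placed at $y$, and a finitely generated
module $M$ of slope at most $r$ placed at $0$. Call $u(f)$ \emph{admissible}
if $u\in V_+$ and $\deg f+1\le r\Delta$. Define the \emph{size} of $u(f)$ to be
$r(\Delta-1)-\deg f$. An admissible operator has size at least $1-r$, and its
size is at most its height. By \eqref{comm}, each term of a commutator has size
at least the sum of the two sizes.

For a generator $u$ put $\ell=\lfloor r\Delta\rfloor$. For $k<\ell$ and
$n\ge1$ we have the following actions of admissible operators:
\begin{align}
u(\zeta^k)(l\otimes w)&=l\otimes u_kw
+\sum_{j\ge0}\binom kj y^{k-j}u_jl\otimes w,\label{red1}\\
u\Bigl(\frac{(\zeta/y)^\ell}{(\zeta-y)^n}\Bigr)(l\otimes w)
&=u_{-n}l\otimes w+\sum_{j\ge1}\binom\ell j y^{-j}u_{j-n}l\otimes w
+\sum_{k\ge\ell}c_ky^{-n-k}l\otimes u_kw,\label{red2}
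\end{align}
where the $c_k$ are constants. In each right-hand side, the quantity
$\re(\wt l+\wt w/(1-r))$ is strictly larger for the first term than for the
others. Let $E\subset A$ and $F\subset M$ be graded complements of $C_1(A)$ and
$M^r$. By induction on that quantity, \eqref{red1} and \eqref{red2} reduce
every tensor to the finite-dimensional space $E\otimes F$. Define the
\emph{order} of $y^kl\otimes w$ to be $k-r\re\wt l$. No term in \eqref{red1} or
\eqref{red2} has larger order than the first, so the reduction does not
increase the order.

\begin{lemma}\label{tensor}
Take $y=1$. Let $\cN_m$ be the space of functionals on $A\otimes M$ that vanish
on the image of every product of admissible operators of total size at least
$m$. Then $A\bt M$ exists and $(A\bt M)'=\bigcup_m\cN_m$. The module $A\bt M$
is finitely generated of slope at most $r$. If $M\in\cC$, then
$d(A\bt M)\le d(A)d(M)$.
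\end{lemma}

\begin{proof}
The admissible $u(f)$ with $u$ a generator span a finite-dimensional space
modulo those of size at least $m$. Iterating the reduction, we see that $\cN_m$
is finite-dimensional. Also $\dim\cN_{1-r}\le\dim E\dim F$.

The elements of $\cN=\bigcup\cN_m$ are continuous. Let $\xi\in\cN_m$, let
$g=u(f)$ be arbitrary, and let $b_1,\dots,b_k$ be admissible of large total
size. Write $gb_1\cdots b_k$ as a sum of terms, each a product of some of the
$b_i$ followed by the iterated commutator of $g$ with the others. Either that
product or that commutator has large size. A commutator of large size is a sum
of admissible operators, because $\mathbf 1(f)=0$ when $\deg f\le-2$. Hence
$\xi\circ g\in\cN$, and $\cN$ is a weak module by Theorem \ref{hlz}.

Since $[\omega(\zeta),u(f)]=u((\Delta-1)f-\zeta f')$, the operator $L(0)$
preserves each $\cN_m$. Thus $\cN$ is a generalized module. Applying admissible
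operators $u(\zeta^k)$ repeatedly to a nonzero homogeneous $\xi$ lowers its
weight and leads to a nonzero element of $\cN_{1-r}$. So the real parts of the
weights of $\cN$ are bounded below. Since size is at most height, it follows
that $\cN_{\le m}\subset\cN_{m+C}$. Thus $\cN$ is a module.

The same comparison of size and height shows that every homomorphism in Theorem
\ref{hlz} takes values in $\cN$. Hence $A\bt M=\cN'$. Finally, the annihilator
of $(A\bt M)^r$ in $\cN$ is contained in $\cN_{1-r}$. This gives the remaining
assertions, the last one with $r=0$.
\end{proof}

\section{The results}

Our first result does not require $V$ to be self-contragredient.

\begin{theo}\label{assoc}
Let $M_1,\dots,M_n$ be finitely generated modules, at most one of which is not
in $\cC$, and let $N$ be any module. For $i\ne j$, substitution of
$\cY(w_i,z_i-z_j)w_j$ at $z_j$ gives series that converge absolutely when
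$0<|z_i-z_j|<|z_k-z_j|$ for all $k\ne i,j$. It defines a bijection from the
correlation functions of type $(N;\dots,M_i\bt M_j,\dots)$ to those of type
$(N;M_1,\dots,M_n)$.

Analytic continuation therefore gives natural associativity isomorphisms and
braidings $c$. The identities of a braided monoidal category hold for all
tensor products of finitely generated modules with at most one factor outside
$\cC$.
\end{theo}

When all factors lie in $\cC$, this is the vertex tensor category structure of
\cite{H4}. From now on we suppress associativity and unit isomorphisms.

Suppose that $V\cong V'$. Then $V$ is simple, since a nonzero ideal must pair
nontrivially with $\mathbf 1$. For a module $W$, put
$Y_{WV}(b,x)u=e^{xL(-1)}Y(u,-x)b$ and $\cE=Y_{WV}^\dagger$. The operator $\cE$
has type $\binom{V}{W\,W'}$ and is nondegenerate in both arguments. For
$W\in\cC$ it defines a morphism $e:W\bt M\to V$ for every finitely generated
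$M\subset W'$. When $W'$ is finitely generated and $D\in\cC$, put
\[
\beta_D=(1_D\bt e)(c_{D,W}^{-1}\bt1):\ W\bt D\bt W'\longrightarrow D .
\]

\begin{propo}\label{sym}
Assume that $V\cong V'$ and $0\ne W\in\cC$. Then $W'$ is finitely generated.
Moreover, there are $A,B\in\cC$ with $A\bt A\ne0$ and a surjection
$\varphi:A\bt W'\to B$ with the following properties, where $Q=A\bt B$.
\begin{enumerate}
\item Consider the $\overline Q$-valued function
\[
q(l,l',w;x_1,x_2)=\cY(l,x_1)\varphi(\cY(l',x_2)w).
\]
Continuation along a loop in $\{x_1x_2(x_1-x_2)\ne0\}$ composes $q$ with an
automorphism of $Q$. Continuation to $|x_2|>|x_1|$ gives $q(l',l,w;x_2,x_1)$
composed with an automorphism of $Q$.
\item The morphism $\beta_{A\bt A}$ factors through $1_W\bt1_A\bt\varphi$.
\end{enumerate}
\end{propo}

\begin{theo}\label{dual}
If $V\cong V'$ and $W\in\cC$, then $W'\in\cC$.
\end{theo}

This leads to the main result.

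\begin{theo}\label{main}
Let $V$ be a strongly finitely generated self-contragredient vertex operator
algebra of CFT type. Then the category of $C_1$-cofinite grading-restricted
generalized $V$-modules is closed under submodules, quotients and
contragredients, and its objects have finite length. It is a rigid abelian
braided tensor category, with duals given by contragredients and ribbon twist
$e^{2\pi iL(0)}$.
\end{theo}

A simple algebra of CFT type with $L(1)V_{(1)}=0$ is self-contragredient
\cite{L}. So the theorem applies, for example, to all simple affine algebras
and all simple principal $W$-algebras at noncritical levels. Quasi-lisse
algebras are strongly finitely generated by definition \cite{AK}, and we obtain
\cite[Conjecture 1.1]{CMY}:

\begin{corol}
For a simple self-contragredient quasi-lisse vertex operator algebra of CFT
type, the $C_1$-cofinite modules are closed under contragredients.
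\end{corol}

By \cite{HKL,CKM}, a conformal extension $U\supset V$ that belongs to an
abelian vertex tensor category of $V$-modules is a commutative algebra in it.
The $U$-modules in that category are the local modules of this algebra, and
they form a vertex tensor category. Hence:

\begin{corol}
Let $U$ be any vertex operator algebra with a conformal subalgebra $V$ as in
Theorem \ref{main}, and suppose that $U$ is $C_1$-cofinite over $V$. Then the
$U$-modules that are $C_1$-cofinite over $V$ form an abelian braided tensor
category. It is closed under contragredients, and its objects have finite
length.
\end{corol}

If $V$ is a tensor product of minimal Virasoro vertex operator algebras, every
$V$-module is $C_1$-cofinite. The corollary then gives the braided tensor
categories of \cite{H1}.

\begin{exam}
The hypothesis $V\cong V'$ cannot be dropped. Let $c$ be transcendental. Then
$L(c,0)$ is the universal Virasoro vertex operator algebra, and the Verma
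module $M=M(c,2)$ is irreducible, so $M'\cong M$. Let $V=L(c,0)\oplus M$ be the
square-zero extension \cite{L}. It is of CFT type, and it is strongly generated
by $\omega$ and the lowest weight vector $v$ of $M$. We have $V\in\cC$. But $v$
acts as zero on the ideal $M$, so $C_1(M)=\sum_{n\ge2}L(-n)M$ has infinite
codimension. Thus $V$ has a submodule outside $\cC$. Since $M'$ is a quotient
of $V'$, also $V'\notin\cC$.
\end{exam}

\section{Proof of Theorem \ref{assoc}}

By skew-symmetry we may assume $M_i\in\cC$. Let $s$ be the index of the module
outside $\cC$, and put $s=j$ if there is none. Put $\epsilon=z_i-z_j$ and
$|w|=\lfloor\re\wt w\rfloor$. Fix $m$, and consider tensors
$t=\nu\otimes w_1\otimes\cdots\otimes w_n$ with $\nu\in N'_{\le m}$, with
homogeneous factors, and with $w_s\in G_pM_s$ a monomial. Set
\[
\rho(t)=p+\sum_{k\ne s}|w_k|,\qquad
\varpi(t)=\begin{cases}|w_i|+|w_j|&\text{if }s=j,\\
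\rho(t)&\text{if }s\ne j.\end{cases}
\]

\medskip\noindent\emph{The differential equations.}
We rewrite $t$ by Ward identities of two kinds.
\begin{itemize}
\item[(a)] If $w_k=u_{-1}\tilde w$ with $k\ne s$ and $u\in V_+$, use
$f=(\zeta-z_k)^{-1}\bigl((\zeta-z_s)/(z_k-z_s)\bigr)^{\Delta-1}$. All resulting
terms have smaller $\rho$.
\item[(b)] If $w_s=u_k\tilde w$ with $k\le\Delta-2$, use $f=(\zeta-z_s)^k$. In
the resulting terms $\rho$ is no larger and the monomial is shorter.
\end{itemize}
Both operators have positive height, so they preserve $N'_{\le m}$. The process
therefore ends at a fixed finite set of tensors $t_a$.

A term that changes $\varpi$ by $h$ has a coefficient of order at least $h$
along $\epsilon=0$. To see this, suppose first that $s\ne j$. Then $\varpi$
never increases, and a pole occurs only in (a) with $k\in\{i,j\}$, when a mode
$u_a$ acts on the other member of the pair. The pole has order $a+1$, and
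$\rho$ drops by $a+1$. Now suppose that $s=j$. In (a) with $k\ne i$, the
function $f$ vanishes to order $\Delta-1$ at $z_j$, which gives the claim. In
the remaining cases the claim follows from the homogeneity of $f$ in
$\zeta-z_j$ and $\epsilon$. Thus every solution of the Ward identities
satisfies
\begin{equation}\label{lattice}
\epsilon^{\varpi(t)}I(t)=\sum_a\gamma_a\,\epsilon^{\varpi(t_a)}I(t_a),
\end{equation}
where the $\gamma_a$ have poles only along the diagonals other than
$\epsilon=0$.

Consequently the vector $(\epsilon^{\varpi(t_a)}I(t_a))_a$ satisfies a first
order linear system with holomorphic coefficients on configuration space, and
the equation in $\epsilon$ has a regular singular point at $\epsilon=0$. The
series obtained by substituting $\cY(w_i,\epsilon)w_j$ satisfy the Ward
identities and the derivative property formally. So they converge in the stated
region and extend to a correlation function. The substitution is injective
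because the coefficients of $\cY$ span $M_i\bt M_j$.

\medskip\noindent\emph{Surjectivity.}
Let $I$ be a correlation function. By \eqref{lattice}, $I(t)$ has an expansion
in powers of $\epsilon$ and $\log\epsilon$ whose exponents have real part at
least $-\varpi(t)-C$. Let $d$ denote the factors of $t$ other than $w_i$ and
$w_j$, and put $\varpi(d)=\varpi(t)-|w_i|-|w_j|$. For $\alpha\in\C$, let
$\xi_{d,\alpha}(w_i\otimes w_j)$ be the coefficient of
$\epsilon^{\alpha-\wt w_i-\wt w_j}(\log\epsilon)^0$ in $I(t)$. Then
\begin{equation}\label{lower}
\xi_{d,\alpha}\ne0\quad\Longrightarrow\quad\re\alpha\ge-\varpi(d)-C.
\end{equation}

We apply Lemma \ref{tensor}, with $r$ the slope of $M_j$. Let
$g=u(\zeta^a(\zeta-1)^b)$ be admissible. Consider the Ward identity for
$(\zeta-z_j)^a(\zeta-z_i)^b$, expanded in $\epsilon$ at the other points. It
expresses $\xi_{d,\alpha}\circ g$ as a combination of functionals
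$\xi_{d',\alpha'}$. Here $\re\alpha'\le\re\alpha-\operatorname{height}(g)$, and
$d'$ is obtained by applying a mode of $u$ to one factor of $d$.

If $s=j$, then $\varpi(d')=0$. If $s\ne j$, then $r=0$ and
$\varpi(d')\le\varpi(d)+\Delta-1$, while the size of $g$ is its height minus
$\Delta-1$. In both cases
\[
\re\alpha'+\varpi(d')\le\re\alpha+\varpi(d)-\operatorname{size}(g).
\]
By \eqref{lower} and Lemma \ref{tensor}, $\xi_{d,\alpha}\in(M_i\bt M_j)'$.

The part of $I(t)$ with exponent $\alpha-\wt w_i-\wt w_j$ equals
$\langle\xi_{d,\alpha},\cY(w_i,\epsilon)w_j\rangle$. Indeed, both have the
$L(-1)$-derivative property, and they agree at $\epsilon=1$. In particular
$\xi_{d,\alpha}$ has weight $\alpha$. Define
$J(d\otimes v)=\langle\xi_{d,\alpha},v\rangle$ for $v$ of weight $\alpha$.
Since the coefficients of $\cY$ span $M_i\bt M_j$, the function $J$ inherits
holomorphy, the Ward identities and the derivative property from $I$.
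Substitution into $J$ gives $I$.

\medskip\noindent\emph{Coherence.}
By induction, each parenthesized tensor product of the $M_k$ represents the
functor sending $N$ to the space of correlation functions. As in
\cite[Part VIII]{HLZ}, continuation along a path gives an isomorphism between
two such products, and it depends only on the homotopy class of the path.

It remains to see that a path within a cluster of points induces the
isomorphism for that cluster tensored with the identity. Rescale the cluster by
a small parameter. The monodromy in this parameter is finite-dimensional, so
$I$ expands in its powers and logarithms, locally uniformly in the shape of the
cluster. This expansion commutes with continuation in the shape. At both ends
of the path its terms are the contributions of the weight spaces of the tensor
product of the cluster. This proves the assertion. The coherence identities now
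follow from the corresponding homotopies of paths. \qed

\section{Proof of Proposition \ref{sym}}

Assume that $V\cong V'$ and $0\ne W\in\cC$. In every tensor product below, at
most one factor is outside $\cC$.

\begin{lemma}\label{faithful}
Let $A_1,A_2\in\cC$, let $l\in A_1$, and let $N\subset A_2$ be a nonzero
submodule. If $\cY(l,x)N=0$ in $A_1\bt A_2$, then $l=0$.
\end{lemma}

\begin{proof}
Choose a finitely generated $M\subset A_2'$ with $\cE(N,x)M\ne0$. The
correlation function of $1\bt e:A_1\bt A_2\bt M\to A_1$ vanishes on
$l\otimes N\otimes M$. Hence $Y_{A_1V}(l,z_1)\cE(N,z_2)M=0$. The coefficients
of $\cE(N,z_2)M$ span a nonzero ideal of $V$, which is $V$. So $l=0$.
\end{proof}

\begin{lemma}\label{growth}
Let $A\in\cC$ and let $M$ be finitely generated. There is $C$ such that
$\dim(A\bt M)_{\le m}\le d(A)\dim M_{\le m+C}$ for all real $m$.
\end{lemma}

\begin{proof}
Let $E$ be a graded complement of $C_1(A)$. Suppose that
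$\xi\in(A\bt M)'_{\le m}$ vanishes on $E\otimes M_{\le m+C}$, with $C$ large.
Let $w=u^1_{k_1}\cdots u^a_{k_a}w_0$ with $w_0\in M_0$ homogeneous. We prove
$\xi(l\otimes w)=0$ by induction, first on $\re\wt l+\sum\wt u^i$ and then on
$\re\wt l$.

Suppose that $l=u_{-1}\tilde l$ with $u\in V_+$. For large $L$, the functional
$\xi$ kills $u((\zeta-1)^{-1}\zeta^{-L})(\tilde l\otimes w)$. This tensor is
$l\otimes w$ plus earlier terms.

Suppose that $l\in E$ and $\re\wt w>m+C$. For reasons of weight, $\xi$ kills
$u^1(\zeta^{k_1})\cdots u^a(\zeta^{k_a})(l\otimes w_0)$. This is again
$l\otimes w$ plus earlier terms, because $u_j$ raises weights by at most
$\Delta-1$ for $j\ge0$. Thus $\xi=0$.
\end{proof}

Put $\ch M(\tau)=\sum_n\tau^{\re n}\dim M_{[n]}$. Finite strong generation
implies $\ch V(\tau)<\infty$ for $0<\tau<1$. By Lemma \ref{growth},
$\ch(A\bt M)\le d(A)\tau^{-C}\ch M$. Let $\qdim M$ be the limit of
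$\ch M/\ch V$ along a fixed ultrafilter with $\tau\to1^-$. It is additive on
exact sequences. For nonzero $A,M\in\cC$ we have
\begin{equation}\label{qdim}
\qdim(A\bt M)\le d(A)\qdim M,\qquad d(A)^{-1}\le\qdim A\le d(A).
\end{equation}
The lower bound holds because $V$ is a quotient of $A\bt M_1$ for any nonzero
finitely generated $M_1\subset A'$, and $\ch M_1\le\ch A$.

\begin{lemma}\label{relation}
For each choice of sign there are $A_0,B_0\in\cC$, a surjection $h:A_0\to A$
onto a simple module, and morphisms $g:A_0\to B_0\bt W$ and $f:B_0\bt W\to A$
such that
\begin{equation}\label{rel}
h\bt1_W=(f\bt1_W)(1_{B_0}\bt c_{W,W}^{\pm1})(g\bt1_W).
\end{equation}
\end{lemma}

\begin{proof}
Write $d=d(W)$ and $W^n=W^{\bt n}$, so that $d(W^n)\le d^n$. A simple quotient
$S$ of $W^n$ satisfies $\dim\Hom(W^n,S)\le d^n$ and, by \eqref{qdim},
$\qdim S\ge d^{-n}$. Let $K_n$ be the supremum of $\dim\Hom(W^n,S)/\qdim S$
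over these $S$. Then $K_1>0$ and $K_n\le d^{2n}$.

For $N\in\cC$ we claim that
\begin{equation}\label{hom}
\dim\Hom(W^n,N)\le K_n\qdim N.
\end{equation}
In a finite filtration of $N$, at most $d^n\qdim N$ factors can be simple
quotients of $W^n$. Choose a filtration with as many such factors as possible.
No other factor receives a nonzero map from $W^n$, since the image would have a
simple quotient. This proves \eqref{hom}.

Let $s_1,\dots,s_n$ act on $W^{n+1}$ by $c^{\pm1}$. Put $\pi_0=1$ and
$\pi_j=s_ns_{n-1}\cdots s_{n-j+1}$. For $j>k$ the braid relations give
\[
\pi_j\pi_k^{-1}=(s_{n-1}\cdots s_{n-k})^{-1}\,s_n\,(s_{n-1}\cdots s_{n-j+1}).
\]
Suppose that $\sum_{j=0}^n(h_j\bt1)\pi_j=0$ with $h_j\in\Hom(W^n,S)$ not all
zero. Let $k$ be the least index with $h_k\ne0$, and multiply on the right by
$\pi_k^{-1}$. We obtain \eqref{rel} with $h=h_k$, $A_0=W^n$, $A=S$, and $B_0$ a
direct sum of copies of $W^{n-1}$.

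If there is no such dependence for any $n$ and $S$, then \eqref{hom} and
\eqref{qdim} give
\[
(n+1)\dim\Hom(W^n,S)\le\dim\Hom(W^{n+1},S\bt W)\le K_{n+1}\,d\,\qdim S .
\]
Hence $K_{n+1}\ge(n+1)K_n/d$ for all $n$. This contradicts $K_n\le d^{2n}$.
\end{proof}

Fix the data of Lemma \ref{relation} for the sign $+$, and put
$f_1=fc_{B_0,W}^{-1}$. Composing \eqref{rel} with $c_{A_0,W}^{-1}$ gives
\begin{equation}\label{rel2}
c_{A,W}^{-1}(1_W\bt h)=(f_1\bt1_W)(1_W\bt g):\ W\bt A_0\longrightarrow A\bt W.
\end{equation}

The module $A'$ is simple, so the adjoint $B_0\bt A'\to W'$ of $f$ has finitely
generated image. Let $N\subset W$ be the annihilator of that image. Then $f_1$
factors through $(W/N)\bt B_0$. By \eqref{rel2}, $1_W\bt h$ factors through
$(W/N)\bt A_0$. Thus $\cY(N,x)A=0$ in $W\bt A$, and Lemma \ref{faithful} gives
$N=0$. This proves that $W'$ is finitely generated. The same holds for the
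contragredient of every object of $\cC$.

For $D\in\cC$ we can now define $[W,D]=(W\bt D')'$. Let $\ev$ be the
intertwining operator of type $\binom{D}{W\,[W,D]}$ with $\ev^\dagger=\cY$.
Composition with $\ev$ identifies morphisms $M\to[W,D]$ with intertwining
operators of type $\binom{D}{W\,M}$. Let $\delta_D:D\bt W'\to[W,D]$ correspond
to $\beta_D$.

Put $X=W\bt W'$, so that $[W,W]=X'$. The transpose $e':V\to X'$ of $e$ is
injective, and it corresponds to the unit isomorphism $W\bt V\to W$. The next
lemma adapts the rigidity criterion of \cite{M1,M2}.

\begin{lemma}\label{coev}
For $B_1,D\in\cC$, the image of any morphism $B_1\to[W,D]$ is contained in
$\im\delta_D$.
\end{lemma}

\begin{proof}
Let $J_\pm\subset X$ be the kernel of the map $X\to X'$ corresponding to
$(1\bt e)(c^{\pm1}\bt1):W\bt X\to W$. Tensor \eqref{rel} with $W'$ and apply
$1\bt e$. We find that $h\bt e$ vanishes on $A_0\bt J$ for every finitely
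generated $J\subset J_\pm$, where $h$ is taken with the same sign. Since
$h\ne0$ and $V$ is simple, $J_\pm\subset\ker e$.

Next we determine the kernel of the transpose $\delta_W':X\to X'$. Let
$\cY_\beta$ be the intertwining operator of $\beta_W$, so that
$\cY_\beta^\dagger=\delta_W'\circ\cY$. By the definition of $\beta_W$,
exchanging $z_1$ and $z_2$ by a half turn continues
\[
\cY_\beta(b_1,z_1)\cY(b_2,z_2)\quad\text{to}\quad
Y_{WV}(b_2,z_2)\cE(b_1,z_1).
\]
Apply the inversion \eqref{inv}. Up to twists, a half turn continues
\[
\ev(b_2,z_2)\,\delta_W'\cY(b_1,z_1)\quad\text{to}\quad
Y_{WV}(b_1,z_1)\cE(b_2,z_2).
\]
So $\delta_W'$ corresponds, up to twists, to $(1\bt e)(c^{\pm1}\bt1)$ for one
of the signs. Twists preserve $J_\pm$, by naturality and the identity
$e(1\bt\theta)=e(\theta\bt1)$. Hence $\ker\delta_W'\subset\ker e$. Taking
annihilators gives $e'(V)\subset\im\delta_W$.

We therefore have a finitely generated $P\subset X$ and a surjection
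$\pi:P\to V$ such that $\beta_W$ restricts to $1_W\bt\pi$ on $W\bt P$. Let
$\psi:B_1\to[W,D]$ correspond to $\psi_1:W\bt B_1\to D$. Since
$\beta_{B_1\bt W}=(1\bt\beta_W)(c_{B_1,W}^{-1}\bt1)$, the composite
\[
B_1\bt P\longrightarrow B_1\bt W\bt W'
\xrightarrow{\ \psi_1c_{B_1,W}\bt1\ }D\bt W'
\xrightarrow{\ \delta_D\ }[W,D]
\]
equals $\psi\bt\pi$. Its image is $\im\psi$.
\end{proof}

We now finish the proof. Let $\tilde f:B_0\to[W,A]$ correspond to $f_1$, and
put $\tilde g=(1\bt e)(g\bt1):A_0\bt W'\to B_0$. By \eqref{rel2},
$\delta_A(h\bt1)=\tilde f\tilde g$. Together with Lemma \ref{coev}, this shows
that $\im\delta_A=\im\tilde f$. Call this module $B$. It is a quotient of
$B_0$, so $B\in\cC$. Let $\varphi:A\bt W'\to B$ be induced by $\delta_A$.

We have $A\bt A\ne0$ by Lemma \ref{faithful}. Property 2 holds because
$\beta_{A\bt A}=(1\bt\beta_A)(c_{A,W}^{-1}\bt1\bt1)$.

For property 1 it suffices to show that $c_{A,A}\bt1$ and
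$1\bt c_{W',A}c_{A,W'}$ induce automorphisms of the quotient $Q$ of
$A\bt A\bt W'$. Since weight spaces are finite-dimensional, it is enough that
each of them, or its inverse, preserves $\ker(1\bt\varphi)$.

The double braiding is $\theta_{A\bt W'}(\theta_A\bt\theta_{W'})^{-1}$. It
preserves $\ker\varphi$, because $\theta_A$ is a scalar and
$\beta_A(1\bt1\bt\theta_{W'})=\beta_A(\theta_W\bt1\bt1)$. For the other map,
naturality and $\varphi(h\bt1)=\tilde f\tilde g$ give
\[
(1\bt\varphi)(c_{A,A}^{-1}\bt1)(h\bt1\bt1)
=(1\bt\tilde f)\,c_{A,B_0}^{-1}\,(1_{B_0}\bt\beta_A)(g\bt1\bt1)
\]
on $A_0\bt A\bt W'$. The right-hand side factors through $1_{A_0}\bt\varphi$.
Since $h$ is surjective and $\bt$ is right exact, $c_{A,A}^{-1}\bt1$ preserves
$\ker(1\bt\varphi)$. \qed

\section{Proof of Theorem \ref{dual}}

By Proposition \ref{sym} and Lemma \ref{slope}, the slopes of the modules $W'$
with $W\in\cC$ have a maximum $r<1$. We assume $r>0$ and derive a
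contradiction. Choose $W\in\cC$ such that $W'$ has slope $r$.

\medskip\noindent\emph{A Whittaker functional.}
By $(*)$, the modes $u_k$ with $u\in V_+$ and $k+1=r\Delta$ induce commuting
operators on $W'/(W')^{r-}$. So does $L(-1)$, which commutes with them there.
These operators raise weights. By Lemma \ref{slope} and the graded Nakayama
lemma, $W'/(W')^{r-}$ is finitely generated over the polynomial ring on those
modes that come from generators. It is infinite-dimensional, so its support
contains a point other than the origin.

Take a common eigenfunctional $\lambda_1$ of all our operators on the
finite-dimensional fiber at that point. Let $\chi(u)$ and $\eta$ be the
eigenvalues of $u_{r\Delta-1}$ and $L(-1)$. Then $\chi\ne0$. Choose a coset
$\alpha+\Z$ of weights on which $\lambda_1\ne0$. Let $\mu$ be an indeterminate.
Put $\lambda(w)=\lambda_1(w)\mu^{\wt w-\alpha}$ on this coset and $\lambda=0$
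on the others. Then $\lambda\circ L(-1)=\eta\mu\lambda$, and for $u\in V_+$,
\begin{equation}\label{whit}
\lambda\circ u_k=\begin{cases}0&\text{if }k+1<r\Delta,\\
\chi(u)\mu^{(1-r)\Delta}\lambda&\text{if }k+1=r\Delta.\end{cases}
\end{equation}
Since $\chi\ne0$, the map $\lambda$ is nonzero on weight spaces of arbitrarily
large weight.

For a finitely generated module $Z$ of slope at most $r$, let $H^+(Z)$ be the
quotient of $Z[\mu]$ in which these modes act by the scalars in \eqref{whit}.
It is a finitely generated graded $\C[\mu]$-module, with $\mu$ of weight $1$.
Hence $H(Z)=H^+(Z)[\mu^{-1}]$ is free over $\C[\mu^{\pm1}]$. Let $R$ be its
rank, and fix a homogeneous basis. The projection extends to a map
$\overline Z\to\C((\mu))^R$. For $v_1,\dots,v_R\in\overline Z$, write $[v_j]_j$
for the determinant of their images. An automorphism of $Z$ multiplies all such
determinants by one nonzero complex number.

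\medskip\noindent\emph{Three determinants.}

\begin{lemma}\label{det1}
Let $Z=A\bt M$, where $A\in\cC$ and $M$ is finitely generated of slope at most
$r$. The images of the vectors $\cY(l,1)w$ span $\C((\mu))^R$. There are
constants $\kappa$ and $C$ such that, for all homogeneous $l_j$ and $w_j$, the
determinant $[\cY(l_j,y)w_j]_j$ is a finite linear combination of monomials
\[
\mu^k\,y^{\,k+\kappa-\sum(\wt l_j+\wt w_j)}\qquad\text{with}\qquad
k\le C+\sum_j\re\bigl((1-r)\wt l_j+\wt w_j\bigr).
\]
In particular, the exponents of $y$ have real part at most
$C-r\sum\re\wt l_j$.
\end{lemma}

\begin{proof}
Let $\cH$ be the quotient of $(A\otimes M)[\mu,y^{\pm1}]$ in which each
admissible $u(f)$ acts by $f_{r\Delta-1}\chi(u)\mu^{(1-r)\Delta}$. This scalar
is zero if $r\Delta\notin\Z$. The module $\cH$ is graded, with $y$ of weight
$-1$, and it carries the connection $\nabla=\partial_y+L(-1)\otimes1$. The map
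$l\otimes w\mapsto\cY(l,y)w$, followed by the projection, factors through $\cH$
and takes $\nabla$ to $\partial_y$.

The reduction by \eqref{red1} and \eqref{red2} remains valid in $\cH$. The only
new terms are multiples of $l\otimes w$ and of $y^{-\ell}l\otimes w$, which
occur when $\ell=r\Delta$ and, respectively, $k=\ell-1$ or $n=1$. They come
earlier in the induction and have the same order as the first term. So $\cH$ is
generated by $E\otimes F$, and the reduction does not increase the order.

Let $\cH_1=\cH/(y-1)\cH$. A functional on $\cH_1/\mu^a\cH_1$ is a tuple of
functionals on $A\otimes M$. Each of them is killed by products of admissible
operators of large total size, and so lies in $Z'$ by Lemma \ref{tensor}.
Therefore $\cY(\cdot,1)$ induces isomorphisms
\[
\cH_1/\mu^a\cH_1\cong H^+(Z)/\mu^aH^+(Z)\qquad(a\ge1).
\]
This proves the first assertion and shows that $\cH_1$ has rank $R$. By
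homogeneity $\cH$ also has rank $R$.

The ring $\C[\mu y]$ is a principal ideal domain. Hence $\cH$ modulo torsion is
free with a homogeneous basis. Let $\Lambda$ be a homogeneous generator of its
$R$-th exterior power. By the statement about orders,
\begin{equation}\label{wedge}
\bigwedge_j(l_j\otimes w_j)=\gamma\Lambda,\qquad
\gamma\in\C[\mu,y^{\pm1}],\qquad\deg_y\gamma\le C-r\sum_j\re\wt l_j.
\end{equation}

We have $\nabla\Lambda=a\Lambda$ with $a\in y^{-1}\C[\mu y]$. Take a nonzero
wedge $\gamma\Lambda$ as in \eqref{wedge} and apply $\nabla^n$. The result is a
sum of wedges in which $\sum\wt l_j$ has increased by $n$. Thus
$\deg_y(\partial_y+a)^n\gamma\le C-rn$. If $\deg_ya\ge0$, this degree would be
$\deg_y\gamma+n\deg_ya$, which is impossible because $r>0$. So $a$ is a
constant multiple of $y^{-1}$.

It follows that the determinant evaluated on $\Lambda$ is a power of $y$ times
a series in $\mu$. By homogeneity that series is a monomial. The lemma now
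follows from \eqref{wedge} and homogeneity.
\end{proof}

Now take $A$, $B$, $\varphi$, $Q$ and $q$ from Proposition \ref{sym}, and put
\[
D=A\bt A,\qquad Z=Q\bt D'.
\]
By the maximality of $r$, the module $D'$ has slope at most $r$. So do
$B\bt D'$ and $Z$, by Lemma \ref{tensor}. All determinants below refer to this
$Z$.

\begin{lemma}\label{det2}
Fix finite sets of homogeneous vectors in $A$ and in $D'$. There are constants
$\kappa$ and $C$ with the following property. For $l_j$ and $n_j$ in these sets
and for all $b_j\in B$, the series in $x$
\[
(1+x)^{-\kappa}\,[\cY(\cY(l_j,x)b_j,1)n_j]_j
\]
contains only exponents of real part at most $C$.
\end{lemma}

\begin{proof}
The entries come from the universal correlation function of type $(Z;A,B,D')$
at the points $(1+x,1,0)$. By Theorem \ref{assoc}, the coefficient of each
power of $\mu$ in the determinant continues to $\C\setminus\{0,-1\}$. The
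monodromy is given by automorphisms of $Z$, so it multiplies the determinant by
constants.

At $x=-1$ the entries expand through $A\bt D'$. The exponents there are thus
bounded below in terms of the $l_j$ and $n_j$ alone. Hence, for suitable
$\kappa_0$ and $\kappa$, each coefficient is $x^{\kappa_0}(1+x)^\kappa$ times a
Laurent polynomial in $x$.

At infinity the entries are $\cY(l_j,1+x)\cY(b_j,1)n_j$, under an isomorphism
$Z\cong A\bt(B\bt D')$. Expand in the weight components of $\cY(b_j,1)n_j$. By
Lemma \ref{det1}, the exponents of $1+x$ are bounded above, independently of
the $b_j$ and of the power of $\mu$. This bounds the degrees of the Laurent
polynomials.
\end{proof}

For a quadruple $t=(l,l',w,n)$ of homogeneous vectors in
$A\times A\times W'\times D'$, put
\[
F(t)=\cY\bigl(q(l,l',w;x_1,x_2),1\bigr)n,\qquad
\cD(t_1,\dots,t_R)=[F(t_j)]_j .
\]
We regard $F(t)$ as a formal sum over the weight components of $q$. Thus
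$\cD=\sum_s\cD_s$, where $\cD_s$ is a multivalued function that is homogeneous
of degree $s$ in $(x_1,x_2)$ up to logarithms. The degrees $s$ lie in finitely
many sets $s_0+\mathbb N$.

\begin{lemma}\label{det3}
Let the triples $(l_j,l_j',n_j)$ range over a fixed finite set. There are a
constant $C$ and a series
\[
\Xi=x_1^{a_1}x_2^{a_2}(x_1-x_2)^{a_3}(1+x_1)^\kappa(1+x_2)^\kappa
\]
such that, for all homogeneous $w_j\in W'$,
\[
\cD(t_1,\dots,t_R)=\Xi P,\qquad P\in\C[x_1^{\pm1},x_2^{\pm1},\mu^{\pm1}],\qquad
\deg_\mu P\le C+(1-r)\sum_j\re\wt w_j .
\]
Moreover, $\cD(t_1,\dots,t_R)\ne0$ for some choice of quadruples.
\end{lemma}

\begin{proof}
Apply Lemma \ref{det1} to $Q\bt D'$ at $y=1$. It shows that $\cD_s$ is a
Laurent polynomial in $\mu$, with
\begin{equation}\label{mudeg}
\deg_\mu\cD_s\le C+(1-r)\Bigl(\re s+\sum_j\re\wt w_j\Bigr).
\end{equation}

By property 1 of Proposition \ref{sym}, each loop multiplies all the $\cD_s$ by
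one constant. Along the lines $x_1=0$, $x_2=0$ and $x_1=x_2$ the singularities
are regular. Along $x_1=x_2$ the function $q$ expands through $A\bt A$, so the
exponents are bounded below in terms of the $l_j$ and $l_j'$ alone. We can
therefore choose $a_1,a_2,a_3$, independent of the $w_j$, so that
$\cD/(x_1^{a_1}x_2^{a_2}(x_1-x_2)^{a_3})$ is a formal sum of homogeneous
Laurent polynomials in $x_1,x_2$. Take $\kappa$ from Lemma \ref{det2}, for the
set of all the $l_j$ and $l_j'$. Then $P=\cD/\Xi$ is a formal sum of the same
kind.

Expand $\cD$ in the region $|x_1|>|x_2|$. The exponents of $x_2$ are bounded
below. The coefficient of each power of $x_2$ and $\log x_2$ is a finite sum of
determinants as in Lemma \ref{det2}. So the exponents of $x_1$ in
$(1+x_1)^{-\kappa}\cD$ are bounded above, independently of the $w_j$. Dividing
by the other factors of $\Xi$, expanded in nonnegative powers of $x_2$,
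preserves such a bound. Hence $\deg_{x_1}P\le C$.

By the exchange symmetry in Proposition \ref{sym}, the same argument gives
$\deg_{x_2}P\le C$. Thus $P$ is a Laurent polynomial of total degree at most
$2C$. It involves only those $\cD_s$ with $\re s$ bounded above independently
of the $w_j$. Now \eqref{mudeg} gives the bound on $\deg_\mu P$.

Suppose that $\cD=0$ for all quadruples. The span of the functions
$q(l,l',w;x_1,x_2)$ over $\C[x_1,x_2]$ is stable under $L(0)$ acting on $Q$.
Indeed, $L(0)$ acts as the sum of $L(0)$ on the three arguments, $x_1L(-1)$ on
$l$, and $x_2L(-1)$ on $l'$. So the determinant still vanishes after any
polynomial in $L(0)$ is applied to $q$ in each column. Only finitely many
weights contribute to a given $\cD_s$, and we may choose these polynomials to
isolate one weight in each column. The weight components of $q$ span $Q$,
because $\varphi$ is surjective. Hence $[\cY(v_j,1)n_j]_j=0$ for all $v_j\in Q$
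and $n_j\in D'$. This contradicts the first assertion of Lemma \ref{det1}.
\end{proof}

\noindent\emph{A functional on $H(Z)$.}
Let $\varphi_D:D\bt W'\to Q$ be the map $1\bt\varphi$. By property 2 of
Proposition \ref{sym}, $\beta_D$ induces a morphism $W\bt Q\to D$.
Skew-symmetry gives an intertwining operator $\cY_1$ of type
$\binom{D}{Q\,W}$. Its adjoint defines a morphism $\psi:Z\to W'$. By
\eqref{whit}, $\lambda\psi$ factors through $H(Z)$. For $d\in D$ put
\[
\Psi(d,w,n;x)=\lambda\psi\,\cY\bigl(\varphi_D\cY(d,x)w,1\bigr)n .
\]
We continue $\Psi$ to $x=-1$, separately for each power of $\mu$.

By the definition of $\beta_D$, the iterate
$\cY_1(\varphi_D\cY(d,z_1-z_2)w,z_2)$ has an analytic continuation equal to
$Y_{DV}(d,z_1)\cE_1(w,z_2)$. Here $\cE_1$ is obtained from $\cE$ by
skew-symmetry. By \eqref{inv}, the iterate with $\cY_1^\dagger$ in place of
$\cY_1$ continues to $\cE_1^\dagger(w,z_2)G(d,z_1)$, up to twists, where
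$G=Y_{DV}^\dagger$ has type $\binom{V}{D\,D'}$. We absorb the twists into $G$
and $\cE_1$. The operator $\cE_1^\dagger$ has type $\binom{W'}{W'\,V}$, so it
equals $Y_{W'V}(\vartheta\,\cdot,z_2)$ for an endomorphism $\vartheta$ of $W'$.
Since $\cE$ is nondegenerate, $\vartheta$ is an automorphism. Thus, with
$z=1+x$, a continuation of $\Psi(d,w,n;x)$ to small $z$ is
\begin{equation}\label{cont}
e^{\eta\mu}\,\lambda\bigl(Y(G(d,z)n,-1)\vartheta w\bigr).
\end{equation}
By \eqref{whit}, $\lambda(Y(u,-1)w)$ is a Laurent polynomial in $\mu$ for each
$u$ and $w$.

\medskip\noindent\emph{The contradiction.}
Fix $t_1,\dots,t_R$ with $\cD(t_1,\dots,t_R)\ne0$. The operator $G$ is nonzero
and $V$ is simple. So we can fix homogeneous $l_0,l_0',n_0$ such that
$G(\cY(l_0,x_0)l_0',z)n_0$ has a nonzero component $g_0(x_0,z)\mathbf 1$ in
$V_{(0)}$. Let $w_0\in W'$ be homogeneous with $\lambda(\vartheta w_0)\ne0$.
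Put $m=\re\wt w_0$, which can be arbitrarily large, and
$t_0=(l_0,l_0',w_0,n_0)$. From now on, constants do not depend on $w_0$.

Apply Cramer's identity to the images of $F(t_0),\dots,F(t_R)$, and divide by
the invertible series $\Xi$. By Lemma \ref{det3} we obtain a relation
\[
\sum_{j=0}^RP_j(x_1,x_2,\mu)F(t_j)=0
\]
among these images. The $P_j$ are Laurent polynomials, $P_0$ is nonzero and
independent of $w_0$, and $\deg_\mu P_j\le(1-r)m+C$.

Apply $\lambda\psi$ and expand in $x_0=x_1-x_2$. In this region $q$ is
$\varphi_D\cY(\cY(l,x_0)l',x_2)w$. So each coefficient in $x_0$ is a finite
linear relation among the functions $\Psi$, with Laurent polynomials in $x_2$
and $\mu$ as coefficients. Continue these relations to $x_2=z-1$ with $z$
small. By \eqref{cont},
\begin{equation}\label{last}
\sum_{j=0}^RP_j(z-1+x_0,z-1,\mu)\,
\lambda\Bigl(Y\bigl(G(\cY(l_j,x_0)l_j',z)n_j,-1\bigr)\vartheta w_j\Bigr)=0 .
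\end{equation}

The $P_j$ are now power series in $x_0$ and $z$. The component of
$G(\cY(l_j,x_0)l_j',z)n_j$ in $V_{(k)}$ is homogeneous in $(x_0,z)$, up to
logarithms, of degree $k-\wt l_j-\wt l_j'-\wt n_j$. Let $p_0$ be the nonzero
homogeneous part of $P_0$ of lowest degree in $(x_0,z)$. Take the part of
\eqref{last} that has the same degree as $p_0g_0$.

The term $j=0$ contributes $p_0\,g_0\,\lambda(\vartheta w_0)$. This is nonzero
and has degree at least $m-C$ in $\mu$. Each term with $j\ge1$ involves only a
fixed finite set of components $V_{(k)}$, and $w_j$ is fixed. So its degree in
$\mu$ is at most $(1-r)m+C$. Therefore $rm\le C$, which is false for large $m$.

Hence $r=0$, and $W'\in\cC$ for every $W\in\cC$. \qed

\section{Proof of Theorem \ref{main}}

Given Theorem \ref{dual}, the result follows from \cite[Theorem 4.4]{M2}. That
theorem says that $\cC$ is a locally finite abelian ribbon category whenever
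$V$ is simple and self-contragredient and $\cC$ is closed under
contragredients. We include the short deduction from Section 5.

If $N\subset W\in\cC$, then $N'$ is a quotient of $W'$. So $N'\in\cC$, and
hence $N\in\cC$. Thus $\cC$ is abelian, and every submodule of $W$ or $W'$ is
finitely generated. It follows that $W$ is Noetherian and Artinian, so it has
finite length.

Let $X=W\bt W'$. Now $[W,W]=X'$ lies in $\cC$, and Lemma \ref{coev} shows that
$\delta_W:X\to X'$ is surjective. It is bijective because the weight spaces of
$X$ and $X'$ have equal finite dimensions. Put
\[
i=c_{W,W'}\,\delta_W^{-1}\,e':\ V\longrightarrow W'\bt W .
\]
By naturality of the braiding, $\beta_W=(e\bt1)(1\bt c_{W,W'})$. Hence
$(e\bt1)(1\bt i)=1_W$. The endomorphism $j=(1\bt e)(i\bt1)$ of $W'$ then
satisfies $e(1\bt j)=e$. Since $\cE$ is nondegenerate, $j=1_{W'}$. So $W'$ is a
dual of $W$. Finally, $\theta_{W'}$ is the transpose of $\theta_W$, so $\theta$
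is a ribbon twist. \qed

\end{document}
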